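\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\Rad}{\operatorname{Rad}}

\begin{document}

\title{Nearly exponential upper bounds for Folkman numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ramsey theory, Folkman numbers, dependent random choice, containers}
\subjclass[2020]{05D10 (primary), 05C55, 05D40 (secondary)}

\begin{abstract}
The Folkman number $f(k;r)$ is the least order of a $K_{k+1}$-free graph that contains a monochromatic $K_k$ under every $r$-coloring of its edges. For fixed $r$, the known bounds place $\log f(k;r)$ between $k/2$ and $O(k^3)$. We show that $\log f(k;r)=k^{1+o(1)}$ for every fixed $r\ge2$. For two colors we prove $f(k;2)\le 2^{O(k\log\log k)}$, which is within a factor of $\log\log k$ in the exponent of a conjecture of Conlon, Fox, and Sudakov.
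\end{abstract}

\maketitle

\section{Introduction}

We write $G\to(K_k)_r$ if every coloring of the edges of $G$ with $r$ colors contains a monochromatic $K_k$. A $K_{k+1}$-free graph with this property is called \emph{$(k;r)$-Folkman}. The \emph{Folkman number} $f(k;r)$ is the least order of such a graph, and $f(k)=f(k;2)$.

These graphs were shown to exist by Folkman~\cite{Fo} for two colors and by Ne\v set\v ril and R\"odl~\cite{NR} in general, with tower-type bounds. R\"odl, Ruci\'nski, and Schacht~\cite{RRS} applied hypergraph containers to the random graph and obtained
\[
f(k;r)\le 2^{O(k^4\log k+k^3r\log r)}.
\]
Balogh and Samotij~\cite{BS} improved this to $2^{O(k^3r\log r)}$, which to our knowledge is the best bound so far, even for $r=2$. From below, the bound of Erd\H os~\cite{Er} on Ramsey numbers gives $f(k;r)\ge 2^{k/2}$. It was asked in~\cite{RRS} whether $\log f(k)$ is linear in $k$, and Conlon, Fox, and Sudakov~\cite[Section~3.2]{CFS} conjectured that it is.

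Our first result determines $\log f(k;r)$, for every fixed $r$, up to a polylogarithmic factor.

\begin{theorem}\label{thm:r}
There is a constant $c$ such that for all integers $r\ge2$ and $k\ge3$,
\[
f(k;r)\le 2^{k(\log k)^{cr^2}}.
\]
In particular, $f(k;r)=2^{k^{1+o(1)}}$ for every fixed $r$.
\end{theorem}

For two colors we come closer to the conjecture, though we do not prove it.

\begin{theorem}\label{thm:2}
There is a constant $c$ such that $f(k)\le 2^{ck\log\log k}$ for all $k\ge3$.
\end{theorem}

Both proofs start from the following observation. Join completely two graphs of clique number $j$, and suppose that in both of them every fairly large vertex set contains a red $K_j$. The join has clique number $2j$, and it contains a red $K_{2j}$ unless red is sparse between the two sides. We arrange many such joins so that red cannot be sparse in all of them without creating a $K_k$ in another color. For Theorem~\ref{thm:r} we then pass to random triangle-free sets of joins, which have clique number $2j$ and can serve as sides in the next round. For Theorem~\ref{thm:2} the sides are built from smaller Folkman graphs instead.

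\begin{remark}
Several ingredients come from earlier work. Requiring smaller targets in all large vertex sets is central to the work of Arag\~ao, Campos, Dahia, Filipe, and Marciano~\cite{ACDFM} on induced Ramsey numbers. Closest to our approach is Nenadov's paper~\cite{Ne} on the same subject, in which the target is doubled by dependent random choice (see~\cite{FS}); there the clique number need not be controlled. Our Proposition~\ref{prop:amp} and its proof are a variant of his Lemma~2.2. Random blow-ups placed on the lines of a geometry go back to Brown and R\"odl~\cite{BR}; see also~\cite{DR}. Proposition~\ref{prop:sample} is a subsampling statement in the spirit of~\cite{BHHS}, proved with the algorithm of Kleitman and Winston~\cite{KW}. Our lifts imitate the construction of Ruzsa and Szemer\'edi~\cite{RS}, and we use symmetric polynomials as in Blom's key distribution scheme~\cite{Bl}.
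\end{remark}

Section~\ref{sec:r} contains the proof of Theorem~\ref{thm:r}, Section~\ref{sec:2} that of Theorem~\ref{thm:2}, and Section~\ref{sec:end} discusses what remains open. Logarithms are binary unless written $\ln$, and all implied constants are absolute. Families of sets may have repeated members. A family covers a set \emph{evenly} if all elements lie in the same positive number of members. We use Bertrand's postulate without mention.

\section{Proof of Theorem~\ref{thm:r}}\label{sec:r}

Fix $k\ge3$ and $r\ge2$, positive integers $J\le k$ and $t$, and reals $N\ge2$ and $0<\zeta\le1/r$. Put
\begin{equation}\label{eq:theta}
\eps=\frac1{32rk^2}\qquad\text{and}\qquad\theta=\eps^t(2N)^{-J/t}.
\end{equation}
A \emph{step} is a pair $j\to j'$ with $j'\le J$ which is either a \emph{doubling step}, $j'=2j$, or a \emph{unit step}, $j'=j+1\ge3$. One can get from $1$ to $J$ in at most $2\log J$ steps.

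We first describe the objects from which our graphs are assembled. A \emph{frame} is a graph $Z$ together with
\begin{itemize}
\item a family of at most $|Z|$ vertex sets of equal size, called \emph{boxes}, covering $Z$ evenly;
\item a number $\delta(Z)$, the \emph{defect}, such that every vertex of a box $B$ is adjacent to all but at most $\delta(Z)|B|$ vertices of $B$.
\end{itemize}
In the product of two graphs, pairs are adjacent if they are adjacent in both coordinates. The product of two frames is a frame, whose boxes are the products of boxes and whose defect is the sum of the defects. A frame is \emph{basic} if its defect is at most $\zeta^2$. As there are no loops, a basic frame has at least two vertices.

A \emph{template} with frame $Z$ is a graph $T$ on a set $V\times Z$ of \emph{nodes}, in which every \emph{block} $\{b\}\times Z$ induces $Z$. Its boxes are the sets $\{b\}\times B$. Edges between different blocks are \emph{outer}. A clique is \emph{$j$-light} if it has at most $j$ nodes in each block, and $T$ is \emph{$j$-admissible} if its $j$-light cliques have at most $k$ nodes.

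A \emph{host} of $T$ is a graph on a set $V\times Z\times A$ of at most $N$ vertices, with an $r$-coloring of its edges that has no monochromatic $K_k$, and with the following property. Call $\{x\}\times A$ the \emph{fiber} of the node $x$. Whenever $xy$ is an outer edge, each vertex in the fiber of $x$ has at most $(\zeta-\delta(Z))|A|$ non-neighbors in the fiber of $y$. In a host we identify a set of nodes with the union of its fibers.

A \emph{weight} on a finite set is a function $u$ with values in $[0,1]$, and its \emph{mass} $\mu(u)$ is its average over that set. Let $I\subseteq[r]$. A weight $R$ on a set of vertices is \emph{$(I,j,\gamma)$-rich} if the support of every weight $u\le R$ with $\mu(u)\ge\gamma$ contains a $K_j$ in each color of $I$. A weight on a host is \emph{boxwise} $(I,j,\gamma)$-rich if its restriction to every box is $(I,j,\gamma)$-rich.

A \emph{full pair} consists of weights $v,v'$ on two boxes in different blocks. Let $e_i(v,v')$ be the average of $v(x)v'(y)\mathbf 1[xy\text{ is an edge of color }i]$ over the product of their domains, and put
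\[
\ex_{i,\gamma}(v,v')=e_i(v,v')-\eps\mu(v)\mu(v')-\gamma\mu(v)-\gamma\mu(v').
\]
A \emph{thin pair} is defined likewise, except that $v'$ is a weight on a single fiber and the term with $\eps$ is omitted. A pair is \emph{$\gamma$-dense} in color $i$ if $\ex_{i,\gamma}(v,v')\ge\gamma^2$; it remains so when $\gamma$ decreases. The pair is \emph{below} $R$ if $v,v'\le R$.

\begin{definition}
Let $1\le m\le r$ and $\zeta\le\gamma\le\alpha\le1$. An \emph{$(m,\gamma,\alpha)$-verifier} for a step $j\to j'$ is a $j$-admissible template in which $j$-light cliques inside two blocks have at most $j'$ nodes, and for which the following holds. Let $|I|=m$ and $i\in I$, and let $R$ be a boxwise $(I,j,\gamma)$-rich weight on a host, with mass at least $\alpha$ on every block. Then below $R$ there is either a full $\gamma$-dense pair in a color outside $I$, or a $\gamma$-dense pair in color $i$ which is full for a doubling step and thin for a unit step.
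\end{definition}

\begin{definition}
An \emph{$(m,\gamma,\gamma',\kappa)$-gadget} from $j$ to $j'$ is a $j$-admissible template with a family of node sets of equal size, called \emph{ports}. The ports cover the nodes evenly, each port is evenly covered by some of the boxes it contains, and $j$-light cliques inside a port have at most $j'$ nodes. Moreover, whenever $|I|=m$ and $R$ is a boxwise $(I,j,\gamma)$-rich weight on a host, one of the following holds.
\begin{enumerate}
\item[(G1)] Below $R$ there is a full $\gamma$-dense pair in a color outside $I$.
\item[(G2)] There are $(I,j',\gamma')$-rich weights $R_P\le R$ on the ports $P$ whose average mass is at least $\mu(R)-\kappa$.
\end{enumerate}
\end{definition}

Thus a verifier forces a color to be dense somewhere, while a gadget turns boxes rich in $K_j$ into ports rich in $K_{j'}$. The \emph{size} of a verifier is its number of nodes, and the size of a gadget is the larger of its numbers of nodes and ports. Our first lemma provides the verifiers from which we start.

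\begin{lemma}\label{lem:ver}
Let $\Gamma$ be a $(k;r-1)$-Folkman graph on $g$ vertices, with $\Gamma=K_k$ if $r=2$. Let $\alpha\le1$ and $\zeta\le\gamma\le\alpha/(64rg^2)$. There is an $(m,\gamma,\alpha)$-verifier of size $\zeta^{-O(1)}$ with a basic frame in each of the following cases:
\begin{enumerate}
\item[(a)] the step is a doubling step and $m=1$;
\item[(b)] the step is a unit step;
\item[(c)] the step is a doubling step and $r=2$.
\end{enumerate}
\end{lemma}

The main lemma turns a sequence of verifiers into a gadget. The point is that the exponent in the size bound is only polynomial in the number of steps.

\begin{lemma}\label{lem:chain}
Let $j_0\to\dots\to j_n$ be steps and let $\gamma_0,\dots,\gamma_n\in(0,1]$. Suppose that for each $s<n$ there is an $(m,\gamma_s/\theta,\gamma_{s+1}/4)$-verifier for $j_s\to j_{s+1}$ of size at most $S$. Then there is an $(m,\gamma_0,\gamma_n,\zeta)$-gadget from $j_0$ to $j_n$ of size $(S/\zeta)^{O(n^3)}$, whose frame is the product of the frames of the verifiers.
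\end{lemma}

We postpone the proofs of both lemmas and first derive the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:r}]
We use induction on $r$, so there is a graph $\Gamma$ as in Lemma~\ref{lem:ver} with $\log g\le k(\log k)^{c(r-1)^2}$. Fix steps $1=j_0\to\dots\to j_n=k$ with $n\le2\log k$. Set
\begin{gather*}
Y=k(\log k)^{cr^2},\qquad N=2^Y,\qquad J=k,\qquad t=\lceil\sqrt{kY}\rceil,\\
L=\log(64rg^2/\theta),\qquad\lambda_m=(2n)^{m-1}L,\qquad\zeta=2^{-\lambda_{r+1}}.
\end{gather*}
Let $C$ be a large constant. We claim that for every $m\le r$, each of our steps, and every $\alpha\le1$ with $2^{-\lambda_m}\alpha\ge\zeta$, there is an $(m,2^{-\lambda_m}\alpha,\alpha)$-verifier of size at most $\zeta^{-(Cn^3)^m}$ whose frame is a product of basic frames. For $m=1$, and for all unit steps, this follows from Lemma~\ref{lem:ver}.

Suppose that the claim holds for some $m\le r$, and let $\alpha\le1$ satisfy $2^{-\lambda_{m+1}}\alpha\ge\zeta$. Put $\gamma_n=\alpha/2$ and $\gamma_s=\theta2^{-\lambda_m}\gamma_{s+1}/4$. Then
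\[
\gamma_0\ge2^{-n(\lambda_m+L)}\alpha\ge2^{-\lambda_{m+1}}\alpha\ge\zeta.
\]
For every $s<n$, Lemma~\ref{lem:chain} therefore gives
\begin{equation}\label{eq:gadget}
\text{an $(m,\gamma_s,\alpha/2,\zeta)$-gadget from $j_s$ to $k$ of size at most }\zeta^{-(Cn^3)^{m+1}}.
\end{equation}
If $\mu(R)\ge\alpha$, then (G2) is impossible for this gadget. Indeed, some $R_P$ would have mass at least $\alpha-\zeta\ge\alpha/2$, and its support would contain a monochromatic $K_k$. So (G1) holds. If $m<r$ and $j_s\to j_{s+1}$ is a doubling step, we apply this to the color set $I\setminus\{i\}$, where $|I|=m+1$, and see that the gadget is an $(m+1,2^{-\lambda_{m+1}}\alpha,\alpha)$-verifier. This proves the claim.

Now consider \eqref{eq:gadget} with $m=r$, $s=0$, and $\alpha=1$. We have $L=O(\sqrt{kY}\log(rk)+\log g)$, and both $\sqrt{kY}$ and $\log g$ are at most $Y(\log k)^{-cr}$. Hence, for large $c$, the logarithm of the size of the gadget is at most
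\[
(Cn^3)^{r+1}(2n)^rL\le(\log k)^{O(r)}\,Y(\log k)^{-cr}\le Y.
\]
Its frame is a product of at most $Y$ basic frames. As $1/\zeta\ge4^L\ge4^{\sqrt Y}\ge Y$, the defect is at most $\zeta$.

Let $G$ be the graph formed by the outer edges of the gadget. All its cliques are $1$-light, so $G$ is $K_{k+1}$-free. If $G$ had an $r$-coloring without a monochromatic $K_k$, it would be a host with $|A|=1$. The weight $R\equiv1$ is trivially boxwise $([r],1,\gamma_0)$-rich, so (G1) would provide a color outside $[r]$. Thus $G$ is $(k;r)$-Folkman, and it has at most $2^Y$ vertices.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:ver} and~\ref{lem:chain} -- preparations}

For an odd prime $q$, let $\Pi_q$ be the space of polynomials of degree at most two over $\FF_q$; we call them \emph{points}. A \emph{line of direction $s\in\FF_q$} is a set $f+\FF_q\cdot(X-s)^2$, and \emph{collinear} always refers to these $q^3$ lines. We need three simple facts.

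First, the polynomials $(X-s)^2$ for any three distinct values of $s$ are linearly independent. Hence \emph{pairwise collinear points lie on one line}. Note also that distinct points of a line have distinct coefficients of $X^2$.

Second, let $F(X,X')$ be a uniformly random symmetric polynomial of degree at most two in each variable. For $c\ne c'$,
\begin{equation}\label{eq:sym}
\bigl(F(c,\cdot),F(c',\cdot)\bigr)\text{ is uniform on }\{(f,f')\in\Pi_q^2\colon f(c')=f'(c)\}.
\end{equation}
Indeed, for a third element $c''$, the values of $F$ on $\{c,c',c''\}^2$ form a uniformly random symmetric matrix.

Third, let $W$ be a graph with a proper coloring $\col\colon V(W)\to\FF_q$. For a direction $s$ and $z\in\Pi_q$, put a copy of $W$ on the set
\[
\bigl\{(v,\,z+\col(v)(X-s)^2)\colon v\in V(W)\bigr\}.
\]
The union of these copies is the \emph{lift} of $W$. The copies of one direction partition $V(W)\times\Pi_q$. The ends of an edge differ in the second coordinate by a nonzero multiple of $(X-s)^2$. So the copies are induced, every edge lies in exactly one copy, and, by the first fact, every clique lies in one copy.

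\begin{prop}\label{prop:label}
Let $n\ge1$, $0<\beta\le1$, and $q\ge200n\log(2n)/\beta^2$. There are maps $\varphi_\ell\colon\ell\to[n]$, one for each line, such that for every $U\subseteq\Pi_q$ of density at least $\beta$, at least $\beta q^3/4$ lines satisfy
\begin{equation}\label{eq:balanced}
|U\cap\varphi_\ell^{-1}(v)|\ge\frac{\beta q}{4n}\qquad\text{for all }v\in[n].
\end{equation}
\end{prop}

\begin{proof}
Choose all labels $\varphi_\ell(z)$ independently and uniformly. At least $\beta q^3/2$ lines contain at least $\beta q/2$ points of $U$. By Chernoff's bound, each of them violates \eqref{eq:balanced} with probability at most $ne^{-\beta q/(16n)}$. The probability that at least $\beta q^3/4$ of them do so is at most $2^{q^3}(ne^{-\beta q/(16n)})^{\beta q^3/4}<2^{-q^3}$. Take the union bound over $U$.
\end{proof}

The next statement is a form of dependent random choice. For disjoint vertex sets $X_1,\dots,X_n$ of a graph, each carrying a probability measure, draw $t$ vertices independently from each set. Let $\pi_t$ be the probability that all drawn vertices from different sets are adjacent. If $n=2$ and the edge density is $d$, then two applications of Jensen's inequality give $\pi_t\ge d^{t^2}$.

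\begin{prop}\label{prop:join}
Let $|X_i|\le N$ for all $i$, let $j_1,\dots,j_n$ be positive integers with sum at most $J$, and let $\vartheta>0$ satisfy $\vartheta^t\le\pi_t(2N)^{-J}$. If every subset of $X_i$ of measure at least $\vartheta$ contains a $K_{j_i}$, then $X_1\cup\dots\cup X_n$ contains a clique of order $j_1+\dots+j_n$.
\end{prop}

\begin{proof}
We choose cliques $Q_i\subseteq X_i$ of order $j_i$ in turn, keeping their union a clique. Let $p_i$ be the probability that the samples from $X_{i+1},\dots,X_n$ are completely joined to one another and to $Q_1,\dots,Q_i$. We maintain $p_i\ge\pi_t(2N)^{-j_1-\dots-j_i}$, so that $p_i\ge2\vartheta^t$ for $i<n$.

Expose the samples from $X_{i+2},\dots,X_n$. If they are joined as required, let $U$ be the set of vertices in $X_{i+1}$ adjacent to all of them and to $Q_1\cup\dots\cup Q_i$; otherwise let $U$ be empty. Then $p_i$ is the expected $t$-th power of the measure of $U$. So with probability at least $p_i-\vartheta^t\ge p_i/2$, the set $U$ has measure at least $\vartheta$ and contains a $K_{j_{i+1}}$. Some fixed such clique lies in $U$ with probability at least $p_iN^{-j_{i+1}}/2$, and we take it as $Q_{i+1}$.
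\end{proof}

The last tool produces the ports. Fix $\eps',c,c'\in[0,1]$ and $0<\eta\le\alpha\le1/4$. An \emph{instance} on $\Pi_q$ assigns to each point $b$ a finite set $X_b$ with a measure $\nu_b$ of total mass at most $1$. It also assigns to each ordered pair $(b,b')$ of distinct collinear points between $1$ and $1/\eta$ sets $E\subseteq X_b\times X_{b'}$. For weights $u$ on $X_b$ and $u'$ on $X_{b'}$ put
\[
\Phi_{bb'}(u,u')=\max_{E}\ \max_{v\le u,\ v'\le u'}
\left\{\iint(\mathbf 1_E-\eps')vv'\,d\nu_b\,d\nu_{b'}-c\int v\,d\nu_b-c'\int v'\,d\nu_{b'}\right\}\ge0.
\]
It is essential that the bounds below do not depend on the sizes of the sets $X_b$.

\begin{prop}\label{prop:sample}
There is a constant $C$ such that for every prime $q\ge\eta^{-C}$ there is a family $\mathcal P$ of $q^{O(1)}$ subsets of $\Pi_q$ with the following properties. Its members have equal size, cover $\Pi_q$ evenly, and contain no three collinear points. Every instance satisfies one of the following.
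\begin{enumerate}
\item[(a)] There are weights $u_b$ with $\int u_b\,d\nu_b\ge\alpha$ at $\alpha q^3/2$ or more points $b$, such that $\Phi_{bb'}(u_b,u_{b'})\ge\eta$ for at most $\eta q^5$ ordered collinear pairs of these points.
\item[(b)] For all but an $\eta$-fraction of the sets $P\in\mathcal P$, there are no weights $u_b$ with $\int u_b\,d\nu_b\ge2\alpha$ at $2\alpha|P|$ or more points of $P$ such that $\Phi_{bb'}(u_b,u_{b'})=0$ for all collinear pairs of these points.
\end{enumerate}
\end{prop}

\begin{proof}
Let $h=\lceil C'\eta^{-2}\log q\rceil$ for a large constant $C'$. Call an instance \emph{small} if each $X_b$ is $[h]$, with a uniform measure whose total mass is a multiple of $1/h$. There are at most $\exp(q^{O(1)})$ small instances.

\emph{Reduction to small instances.} We show that every instance has a small counterpart such that weights can be transferred in both directions, changing each $\int u_b\,d\nu_b$ by at most $\eta/5$ and each $\Phi_{bb'}$ by at most $2\eta/5$.

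For a bounded class $\mathcal G$ of functions on a finite set, let
\[
\Rad(\mathcal G)=\max_{x_1,\dots,x_h}\EE\sup_{\psi\in\mathcal G}\Bigl|\frac1h\sum_{i=1}^h\sigma_i\psi(x_i)\Bigr|,
\]
where the $\sigma_i$ are independent uniform signs. We use the symmetrization and contraction inequalities~\cite[Lemma~6.3 and Theorem~4.12]{LT}. By the first, for $h$ independent samples from a probability measure, the expected supremum over $\mathcal G$ of the absolute difference between mean and sample mean is at most $2\Rad(\mathcal G)$. By the second, replacing each $\psi$ by $(\psi-a)_+$, for a fixed $a\ge0$, at most doubles $\Rad$.

We replace the spaces $X_b$ one at a time. Maximizing over $v$ first, we get
\[
\Phi_{bb'}(u,u')=\max_E\max_{v'\le u'}\left\{\int u\,\psi_{E,v'}\,d\nu_b-c'\int v'\,d\nu_{b'}\right\},
\]
where
\[
\psi_{E,v'}(x)=\left(\int(\mathbf 1_E(x,y)-\eps')v'(y)\,d\nu_{b'}(y)-c\right)_+\in[0,1].
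\]
There is an analogous formula for $\Phi_{b'b}$. Let $\mathcal G$ consist of the constant $1$ and of all functions on $X_b$ arising in these formulas, over all $b'$, $E$, and weights $v'$. For one set $E$, the corresponding class has $\Rad$ at most
\[
2\max_{x_1,\dots,x_h}\int\EE\Bigl|\frac1h\sum_i\sigma_i(\mathbf 1_E(x_i,y)-\eps')\Bigr|\,d\nu_{b'}(y)\le\frac2{\sqrt h}.
\]
There are at most $2q^2/\eta$ such classes, and changing one sign changes each supremum by at most $2/h$. The bounded differences inequality gives $\Rad(\mathcal G)=O(\sqrt{(\log q)/h})$. The convex hull $\mathcal C$ of $\mathcal G\cup(-\mathcal G)$ has the same value of $\Rad$.

Sample $h$ elements from the normalization of $\nu_b$ (arbitrary ones if $\nu_b=0$), and round the total mass to a multiple of $1/h$. By the two inequalities, some outcome gives a measure $\nu^*$ on $[h]$ with
\[
\Bigl|\int\psi_+\,d\nu_b-\int\psi_+\,d\nu^*\Bigr|\le\eta/5\qquad\text{for all }\psi\in\mathcal C.
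\]
Here functions, and the sets $E$, are pulled back to $[h]$ along the sample. For every weight $u$ on $X_b$, the minimax theorem gives
\[
\min_{u^*\in[0,1]^h}\ \max_{\psi\in\mathcal C}\Bigl(\int u\psi\,d\nu_b-\int u^*\psi\,d\nu^*\Bigr)
=\max_{\psi\in\mathcal C}\Bigl(\int u\psi\,d\nu_b-\int\psi_+\,d\nu^*\Bigr)\le\eta/5.
\]
So some $u^*$ has the same integrals as $u$ against all of $\mathcal G$, up to $\eta/5$. The same holds with the two spaces interchanged. Each $\Phi_{bb'}$ is affected by two replacements, and the reduction follows.

\emph{Containers.} In a small instance, a \emph{label} at $b$ is a weight with values in $\frac1h\mathbb Z$ and integral at least $3\alpha/2$. Two labels at distinct collinear points \emph{conflict} if $\Phi>\eta/2$ in at least one order. Call the small instance \emph{satisfiable} if at least $\alpha q^3/2$ points can be labeled with at most $\eta q^5$ ordered conflicting pairs. If the counterpart of an instance is satisfiable, then (a) holds. On the other hand, weights as in (b) give, after transfer and rounding down, a conflict-free labeling of the same points.

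Fix an unsatisfiable small instance, an order of its labels, and a conflict-free partial labeling. Start with the lists $\mathcal L_b$ of all labels at $b$; they have at most $2^{h^2}$ members. A listed label is \emph{heavy} if the proportions of the nonempty lists that conflict with it sum to more than $\eta q^2$. While there is a heavy label, take the first one. If it is used in our labeling, record it and delete all labels in conflict with it. Otherwise delete it.

Our labels are never deleted, and the set of recorded labels determines the whole run. The sum of $1+\ln|\mathcal L_b|$ over the nonempty lists starts below $2h^2q^3$, never increases, and drops by at least $\eta q^2$ with each recording. Hence at most $2h^2q/\eta$ labels are recorded. So there are at most $\exp(qh^6)$ possibilities for the set $D$ of points whose final list is nonempty. Choosing a random label from each such list gives at most $\eta q^5$ ordered conflicting pairs in expectation. By unsatisfiability, $|D|<\alpha q^3/2$.

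\emph{Sampling.} Draw $2p$ independent uniform points, where $p=\lceil q^{5/4}\rceil$. The expected number of equal pairs and collinear triples is $O(p/\sqrt q)$. So with probability at least $1/2$ the sample contains a set $P$ of $p$ distinct points with no three collinear, and we condition on this event. For a fixed unsatisfiable small instance, Chernoff's bound shows that $P$ has $2\alpha p$ or more points in one of the sets $D$ with probability at most
\[
2\exp(qh^6-\alpha p/3)\le\eta/2.
\]
Take $q^{O(1)}$ independent sets $P$. By Hoeffding's inequality and the union bound, we may assume that for every unsatisfiable small instance this happens for at most an $\eta$-fraction of them. Then every instance satisfies (a) or (b). Translates of instances are instances, so each translate of our family has the same property. Let $\mathcal P$ be the union of all translates, with multiplicities.
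\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:ver} and~\ref{lem:chain} -- details}

\begin{proof}[Proof of Lemma~\ref{lem:ver}]
Richness is not needed here. After scaling $R$ down on each block, we may assume that every block has mass exactly $\alpha$.

For (a), let the frame be a complete graph on $\lceil\zeta^{-2}\rceil$ vertices forming a single box, and take two completely joined blocks. This template is $j$-admissible since $2j\le k$. The restrictions $v,v'$ of $R$ to the two blocks satisfy $\sum_ie_i(v,v')\ge\alpha(\alpha-\zeta)\ge\alpha^2/2$. So in some color $i'$ we have $e_{i'}(v,v')\ge\alpha^2/(2r)\ge\eps\alpha^2+2\gamma\alpha+\gamma^2$. As $|I|=1$, any color will do.

For (b) and (c), blow up each vertex of $\Gamma$ to a class of $M=\lceil16g/\alpha^2\rceil$ vertices, and number the resulting vertices $1,\dots,gM$. Take a prime $q=\zeta^{-O(1)}$ larger than $2gM$ and $\zeta^{-2}$. The frame is $\Pi_q$. Its boxes are the lines with directions in a set $\Sigma$, and two points are adjacent if they share a box. Here $\Sigma=\{1,\dots,(q-1)/2\}$ in case (b) and $\Sigma=\FF_q$ in case (c). There is one block for each $c\in[gM]$, and
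\[
(c,f)\sim(c',f')\quad\text{if $c,c'$ are adjacent in the blow-up and } f(c'-c)=f'(c-c').
\]
A clique with at most one node in each block has at most $k$ nodes. Suppose that a clique has two nodes in block $c$. They differ by a nonzero multiple of $(X-s)^2$ with $s\in\Sigma$, so all nodes of the clique outside this block lie in block $c+s$. In case (b) there is at most one such node, since $-s\notin\Sigma$. Thus the clique has at most $j'$ nodes if it is $j$-light, and both conditions on cliques hold.

Let $F$ be as in \eqref{eq:sym} and put $f_c(X)=F(c,c+X)$. The nodes $(c,f_c)$ span a copy of the blow-up of $\Gamma$. For $w\in V(\Gamma)$, let $v_w$ be the restriction of $R$ to the fibers of those nodes that belong to the class of $w$. Then $\EE\mu(v_w)=\alpha$, and we claim that $\mu(v_w)$ has variance at most $2/M$.

Let $R_c(f)$ be the mass of $R$ on the fiber of $(c,f)$, and let $R_{c,s}(a)=\EE[R_c(f)\mid f(s)=a]-\alpha$ for uniform $f$. The evaluations $f(s)$ are pairwise independent, so Bessel's inequality gives $\sum_s\|R_{c,s}\|_2^2\le1$. By \eqref{eq:sym}, for $c\neq c'$,
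\[
\operatorname{Cov}\bigl(R_c(f_c),R_{c'}(f_{c'})\bigr)=\langle R_{c,c'-c},R_{c',c-c'}\rangle\le\tfrac12\bigl(\|R_{c,c'-c}\|_2^2+\|R_{c',c-c'}\|_2^2\bigr).
\]
Summing over $c$ and $c'$ in the class proves the claim.

By Chebyshev's inequality, with probability at least $1/2$ we have $\mu(v_w)\ge\alpha/2$ for all $w$. In this case pick, independently for each $w$, a vertex with probability proportional to $v_w$. Some edge of $\Gamma$ is mapped to a non-edge with probability at most $g^2\zeta/\alpha\le1/2$. Otherwise some edge has color $i$, because $\Gamma\to(K_k)_{r-1}$. Hence $\sum_{ww'\in E(\Gamma)}e_i(v_w,v_{w'})\ge\alpha^2/8$.

Now choose a uniformly random outer edge, between blocks $c<c'$ say, and uniform vertices $x$ and $y$ in its two fibers. Averaging over $F$, and using the variance bound with the Cauchy--Schwarz inequality for the second estimate, we obtain
\[
\EE\bigl[R(x)R(y)\mathbf 1[xy\text{ has color }i]\bigr]\ge\frac{\alpha^2}{8g^2},\qquad
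\EE[R(x)R(y)]\le\alpha^2+\frac2M\le2\alpha^2.
\]
Also $\EE R(x)=\EE R(y)=\alpha$.

The pair $(x,y)$ can be generated as follows. Choose $c<c'$ and a value $a$. Choose a line of direction $c'-c$ in $\{f\colon f(c'-c)=a\}$. In $\{f'\colon f'(c-c')=a\}$ choose a point in case (b), and a line of direction $c-c'$ in case (c). Finally, choose $x$ and $y$ independently over these two sets. The restrictions of $R$ to the two sets form a thin pair in case (b) and a full pair in case (c). In case (c) we have $g=k$ and so $\eps\le1/(32g^2)$. Thus in both cases the expectation of $\ex_{i,\gamma}$ is at least
\[
\frac{\alpha^2}{8g^2}-\frac{\alpha^2}{16g^2}-2\gamma\alpha\ge\gamma^2,
\]
and one of these pairs is $\gamma$-dense in color $i$.
\end{proof}

Lemma~\ref{lem:chain} follows from two claims. The first treats a single step.

\begin{claim}\label{cl:step}
Suppose that there is an $(m,\gamma,\alpha)$-verifier for $j\to j'$ of size at most $S$, where $\alpha\le1/4$. Then for every $0<\kappa\le1$ there is an $(m,\theta\gamma,4\alpha,\kappa)$-gadget from $j$ to $j'$ with the same frame and of size $(S/(\kappa\zeta))^{O(1)}$.
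\end{claim}

\begin{proof}
Let the verifier have node set $[n]\times Z$. Let $\omega$ be the density of a box in $Z$. Put $(\omega',\eps')=(\omega,\eps)$ for a doubling step and $(\omega',\eps')=(1/|Z|,0)$ for a unit step. Set
\[
\eta=\frac{\kappa\zeta^3}{1000S^2},\qquad c=\omega'\gamma,\qquad c'=\omega\gamma,\qquad\beta=\alpha/2.
\]
Take a prime $q=\eta^{-O(1)}$ to which Propositions~\ref{prop:label} and~\ref{prop:sample} apply.

The gadget has one block for each point of $\Pi_q$. If $b$ and $b'$ lie on a line $\ell$ and have different labels there, we join their blocks as the blocks $\varphi_\ell(b)$ and $\varphi_\ell(b')$ are joined in the verifier. The ports are the sets $P\times Z$ with $P\in\mathcal P$. The blocks met by a clique lie on one line and have distinct labels, and inside a port there are at most two of them. So the conditions on cliques are inherited from the verifier.

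Let $R$ be a boxwise $(I,j,\theta\gamma)$-rich weight on a host, and assume that (G1) fails. Fix $i\in I$ and define an instance as follows. The set $X_b$ is the block $b$ of the host, and $\nu_b$ is $R$ times the uniform probability measure. For each box of block $b$ and each box of block $b'$ (each fiber, for a unit step), there is a set $E$ consisting of the edges of color $i$ between them. We identify a weight $u$ in the instance with the weight $uR\le R$ on the host. Restricting $v$ and $v'$ to the two sets that define $E$ cannot decrease the expression in the definition of $\Phi$. Therefore
\begin{equation}\label{eq:phi}
\Phi_{bb'}(u_b,u_{b'})=\omega\omega'\max\ex_{i,\gamma}(v,v'),
\end{equation}
where the maximum is over the full (respectively, thin) pairs with $v\le u_b$ and $v'\le u_{b'}$.

Suppose that Proposition~\ref{prop:sample}(a) holds, and call a pair of points \emph{bad} if $\Phi\ge\eta$. One of the $\beta q^3/4$ lines that satisfy \eqref{eq:balanced} for the set of weighted points contains at most $4\eta q^2/\beta$ bad pairs. On this line, pick a random weighted point with each label. The expected number of bad pairs picked is at most
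\[
\frac{4\eta q^2}{\beta}\Bigl(\frac{4n}{\beta q}\Bigr)^2<1.
\]
So there is a host of the verifier which has a weight $u\le R$ of mass at least $\alpha$ on each block and no bad pairs. As $\eta\le\omega\omega'\gamma^2$, by \eqref{eq:phi} there is no $\gamma$-dense pair of the relevant kind in color $i$ below $u$. The verifier then gives a full $\gamma$-dense pair in a color outside $I$, contrary to our assumption.

Hence Proposition~\ref{prop:sample}(b) holds for every $i\in I$. All but an $r\eta\le\kappa$ fraction of the ports are not exceptional for any $i$, and we show that $R$ is $(I,j',4\alpha)$-rich on each of these. Then (G2) follows by taking $R_P=R$ on them and $R_P=0$ on the rest.

Let $u\le R$ have mass at least $4\alpha$ on such a port $P\times Z$, and let $i\in I$. At least $2\alpha|P|$ blocks have mass at least $2\alpha$. By (b) and \eqref{eq:phi}, there is a pair $v,v'\le u$ with $\ex_{i,\gamma}(v,v')>0$.

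For a unit step this gives $e_i(v,v')>\gamma\mu(v')$. So for some $y$ in the support of $v'$, the weight $v$ keeps mass more than $\gamma$ when it is set to zero outside the color $i$ neighborhood of $y$. Richness yields a $K_j$ in color $i$ there, and $y$ extends it.

For a doubling step, $e_i(v,v')\le\mu(v)\mu(v')$ implies that $\mu(v),\mu(v')>\gamma$. With respect to the probability measures proportional to $v$ and $v'$, color $i$ has density at least $\eps$, and every subset of either support of measure at least $\theta$ contains a $K_j$ in color $i$. By \eqref{eq:theta} and Proposition~\ref{prop:join}, the support of $u$ contains a $K_{2j}$ in color $i$.
\end{proof}

The \emph{block graph} of a template $T$ joins two blocks if there is an edge between them. Let $\chi_T$ be its chromatic number. The cost of the following composition depends on $\chi_{T_2}$ rather than on the size of $T_2$, and this is what keeps the exponent in Lemma~\ref{lem:chain} small.

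\begin{claim}\label{cl:comp}
Let $T_1$ be an $(m,\gamma,\gamma',\kappa_1)$-gadget from $j$ to $j'$, and let $T_2$ be an $(m,\gamma',\gamma'',\kappa_2)$-gadget from $j'$ to $j''$, where $\gamma\le\gamma'$. Let their frames be $Z_1,Z_2$ and their sizes at most $S_1,S_2$. Then there is an $(m,\gamma,\gamma'',|Z_2|\kappa_1+\kappa_2)$-gadget $T$ from $j$ to $j''$ with frame $Z_1\times Z_2$, size $(2S_1\chi_{T_2})^{O(1)}S_2$, and $\chi_T\le S_1\chi_{T_2}$.
\end{claim}

\begin{proof}
Let $T_1$ and $T_2$ have node sets $V_1\times Z_1$ and $V_2\times Z_2$. Take an odd prime $q=O(S_1\chi_{T_2})$ with $q\ge S_1\chi_{T_2}$. Form the lift of the block graph of $T_2$, and assign distinct directions to the ports of $T_1$.

The nodes of $T$ are the triples $(x,w,z)$, where $x$ is a node of $T_1$, $w\in V_2\times\Pi_q$, and $z\in Z_2$. The block of such a node is given by $w$ and the block of $x$. There are two types of edges.
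\begin{itemize}
\item For each $w$, the nodes with middle coordinate $w$ carry the product $T_1\times Z_2$.
\item For each port $P$ of $T_1$, each copy $\{w_b\colon b\in V_2\}$ in the direction of $P$, and each outer edge $(b,z)(b',z')$ of $T_2$, the set $P\times\{(w_b,z)\}$ is completely joined to $P\times\{(w_{b'},z')\}$.
\end{itemize}
For each such $P$ and copy, and each port $P'$ of $T_2$, the set $\{(x,w_b,z)\colon x\in P,\ (b,z)\in P'\}$ is a port of $T$. The covering conditions and the size bound are immediate. Coloring a block by its coordinate in $V_1$ and the color of its coordinate in $V_2$ bounds $\chi_T$.

Let $Q$ be a $j$-light clique. The nodes of $Q$ with a given $w$ project injectively to a $j$-light clique of $T_1$, and also to a clique of $Z_2$. If only one $w$ occurs, then $|Q|\le k$. If several occur, they lie in one copy, and all first coordinates lie in the corresponding port $P$. The same is true if $Q$ lies in a port of $T$. In these cases $Q$ has at most $j'$ nodes for each $w$, so it projects injectively to a $j'$-light clique of $T_2$. Thus $|Q|\le k$, and $|Q|\le j''$ inside a port.

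Now let $R$ be a boxwise $(I,j,\gamma)$-rich weight on a host of $T$ with fiber $A$, and assume that (G1) fails. For each $w$ and each box $B$ of $Z_2$, the vertices over $V(T_1)\times\{w\}\times B$ form a host of $T_1$ with fiber $B\times A$. Indeed, the proportion of non-neighbors is at most
\[
\bigl(\zeta-\delta(Z_1)-\delta(Z_2)\bigr)+\delta(Z_2).
\]
The boxes of this host are boxes of $T$. So (G2) for $T_1$ gives $(I,j',\gamma')$-rich weights $R_{P,w,B}\le R$ over the sets $P\times\{w\}\times B$. Over $P\times\{w\}\times Z_2$ define $R_{P,w}$ as the minimum of $R_{P,w,B}$ over the at most $|Z_2|$ boxes $B$ through the given node. Then $R-R_{P,w}\le\sum_B(R-R_{P,w,B})$ at each vertex. Since all covers are even, the average mass of the weights $R_{P,w}$ is at least $\mu(R)-|Z_2|\kappa_1$.

For each $P$ and each copy in its direction, the vertices over the sets $P\times\{w_b\}\times Z_2$ form a host of $T_2$ with fiber $P\times A$. The weights $R_{P,w_b}$ together form a boxwise $(I,j',\gamma')$-rich weight on it. Suppose that (G1) holds there, with a pair $v,v'$. Choose two boxes independently from an even cover of $P$, and restrict $v$ and $v'$ accordingly. This preserves the expectation of each of the four terms of $\ex_{i,\gamma'}$, so it yields (G1) for $T$, a contradiction. Hence (G2) holds in all these hosts, and averaging over them gives (G2) for $T$.
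\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Apply Claim~\ref{cl:step} to each verifier with $\kappa=\zeta/(nS^n)$. We get $n$ gadgets of size at most $S_1=(S/\zeta)^{O(n)}$, whose frames have at most $S$ vertices. Combine them by Claim~\ref{cl:comp}, starting from the last step and always taking the new gadget as $T_1$. Throughout, $|Z_2|\le S^n$ and $\chi_{T_2}\le S_1^n$. So each application increases the last parameter by at most $\zeta/n$ and multiplies the size by $S_1^{O(n)}$. The final size is $S_1^{O(n^2)}=(S/\zeta)^{O(n^3)}$.
\end{proof}

\section{Two-color Folkman numbers}\label{sec:2}

In this section the colors are red and blue. We pass from a Folkman graph for $K_j$ to one for $K_{2j}$ or $K_{j+1}$ with the help of the following objects.

A \emph{$(k,\tau)$-tester} is a $K_{k+1}$-free graph, with a partition of its vertices into \emph{parts} and a probability distribution on the edges between different parts, such that
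\begin{itemize}
\item the neighbors of a vertex in any one other part span no clique of order more than $k/2$;
\item if the vertices and the edges are colored so that no $K_k$ has all its edges in one color, then a random edge has the same color as both of its ends with probability at least $\tau$.
\end{itemize}

\begin{lemma}\label{lem:tester}
For every $k\ge3$ there exist
\begin{enumerate}
\item[(a)] a $(k,k^{-O(1)})$-tester on $k^{O(1)}$ vertices whose parts are single vertices;
\item[(b)] a $(k,(\log k)^{-O(1)})$-tester on $2^{O(k)}$ vertices.
\end{enumerate}
\end{lemma}

Call a graph \emph{$k$-robust} if it is $(k;2)$-Folkman and remains so after the deletion of any set of at most a $2^{-C_0k}$-fraction of its vertices. Here $C_0$ is a sufficiently large constant.

\begin{lemma}\label{lem:double}
There is a constant $C$ for which the following holds. Let $j\ge2$, $k\in\{2j,j+1\}$, and $0<\rho<1$. Let $G$ be a $j$-robust graph with $N$ vertices and chromatic number at most $\chi$, and put
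\[
\chi'=2^{Ck}\rho^{-6}\chi\log(2\chi).
\]
There is a graph with $N'\le(\chi')^5N$ vertices and chromatic number at most $\chi'$, which is $k$-robust provided that, for some integer $t\ge1$,
\begin{equation}\label{eq:rho}
\rho\le2^{-Ck}(\log k)^{-Ct}(2N')^{-k/t}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Starting from $k$, halve even numbers and subtract one from odd numbers until $2$ is reached. This gives a sequence $2=k_0<\dots<k_n=k$ with $k_0+\dots+k_s\le4k_s$ for all $s$. Let $\Lambda=\max\{1,\log\log k\}$ and let $B$ be a large constant. Start with the $2$-robust graph $K_2$, and apply Lemma~\ref{lem:double} with $\rho_s=2^{-B\Lambda k_s}$ for $s=1,\dots,n$.

By induction, $\log\chi_s\le8B\Lambda(k_0+\dots+k_s)\le32B\Lambda k_s$, since the increment in the $s$-th application is at most
\[
Ck_s+6B\Lambda k_s+\log(1+32B\Lambda k_s)\le8B\Lambda k_s.
\]
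Consequently, $\log(2N_s)\le160B\Lambda(k_0+\dots+k_s)\le640B\Lambda k_s$. With $t=1280k_s$, the right-hand side of \eqref{eq:rho} is at least $2^{-(1281C+B/2)\Lambda k_s}\ge\rho_s$. So all our graphs are robust, and $f(k)\le N_n\le2^{640B\Lambda k}$.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:tester} and~\ref{lem:double} -- preparations}

Apply Proposition~\ref{prop:label} with the least permitted prime, and join two points if they have different labels on a common line. The resulting graph $W(n,\beta)$ has $(2n/\beta)^{O(1)}$ vertices. Each of its cliques lies on a line and has distinct labels there, and every vertex set of density at least $\beta$ contains a $K_n$.

The next statement is our variant of \cite[Lemma~2.2]{Ne}. Unlike the original, it preserves the clique number.

\begin{prop}\label{prop:amp}
Let $G$ have $N$ vertices and chromatic number $\chi$. Let $0<\eta,\rho<1$, and let $q\ge800\chi\log(2\chi)/(\eta\rho^3)$ be prime. There is a graph $A$ with $\omega(A)\le\omega(G)$, whose vertex set is the union of $q$ disjoint independent sets of size $q^2N$, in which every vertex set of density at least $\rho$ contains a copy of an induced subgraph of $G$ on at least $(1-\eta)N$ vertices.
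\end{prop}

\begin{proof}
Let $\col\colon V(G)\to[\chi]$ be a proper coloring, and apply Proposition~\ref{prop:label} with $n=\chi$ and $\beta=\rho/2$. The vertex set of $A$ is $\Pi_q\times[N]$. For each line $\ell$ choose independently a uniformly random map $\psi_\ell\colon\ell\times[N]\to V(G)$. Call $(z,u)$ \emph{active} on $\ell$ if $\col(\psi_\ell(z,u))=\varphi_\ell(z)$, and join two vertices active on $\ell$ if their images are adjacent. Adjacent vertices lie over distinct collinear points. So the coefficient of $X^2$ defines the required independent sets, and every clique lies over one line and maps to a clique of $G$.

Let $U$ have density at least $\rho$. The points over which $U$ has at least $\beta N$ vertices form a set of density at least $\beta$. Consider a line satisfying \eqref{eq:balanced} for this set. A given set of at least $\eta N$ vertices of $G$ contains no image of an active vertex of $U$ with probability at most $\exp(-\beta^2\eta qN/(4\chi))$. By the union bound over these sets, the line fails to supply the desired subgraph with probability at most $\exp(-\beta^2\eta qN/(8\chi))$. There are at least $\beta q^3/4$ such lines, and all of them fail with probability at most $\exp(-\beta^3\eta q^4N/(32\chi))<2^{-q^3N}$. Take the union bound over $U$.
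\end{proof}

We also need a lower bound on $\pi_t$ for nearly complete multipartite graphs. It is a counting version of the pigeonhole argument familiar from proofs of the Erd\H os--Stone theorem, as in~\cite{BE}.

\begin{prop}\label{prop:count}
Suppose that between any two of the probability spaces $X_1,\dots,X_n$ the non-edges have density at most $\xi$, where $0<8n^2\sqrt\xi\le1$. Then $\log(1/\pi_t)\le4nt+32n^2\xi^{1/4}t^2$.
\end{prop}

\begin{proof}
Call a vertex \emph{typical} if its non-neighbors have measure at most $\sqrt\xi$ in each other set. The atypical vertices of a set have measure at most $n\sqrt\xi\le1/4$. Put $d=8n\sqrt\xi\,t$ and $Q=(2etn/d)^d$, so that $\log Q\le16n\xi^{1/4}t$.

Draw $2t$ vertices from each of $X_1,\dots,X_n$ in turn. We retain some of the draws, all typical and completely joined across different sets. By Markov's inequality, a random vertex of the next set is typical and misses at most $d$ retained draws with probability at least $1/2$. There are at most $Q$ possibilities for the missed draws. So the typical vertices that miss one particular collection of at most $d$ draws have measure at least $1/(2Q)$. With probability at least $(2Q)^{-2t}$ all $2t$ new draws are of this kind. We then retain them and discard the missed ones.

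Since $nd\le t$, with probability at least $(2Q)^{-2tn}$ we end with at least $t$ retained draws in each set. There are at most $2^{2tn}$ ways to select $t$ draws from each set, so $\pi_t\ge(4Q)^{-2tn}$.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:tester} and~\ref{lem:double} -- details}

\begin{proof}[Proof of Lemma~\ref{lem:tester}]
For (a), take $W(k,1/2)$ with the uniform distribution on its edges. Some $K_k$ has all its vertices in one color, and one of its edges must have this color too.

For (b) we may assume, by (a), that $k$ is large. Put $a=\lceil\log^{12}k\rceil$ and $j=\lfloor k/a\rfloor$. We use Section~\ref{sec:r} with $r=2$, $J=j$, $N=2^k$, and $t=\lceil k/\log^6k\rceil$, so that $\log(1/\theta)=O(k/\log^5k)$. Take $n\le2\log k$ steps from $1$ to $j$, and set
\[
\gamma_n=2^{-k/\log^4k},\qquad\gamma_s=\frac{\theta\gamma_{s+1}}{512k^2},\qquad\zeta=\gamma_0=2^{-O(k/\log^4k)}.
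\]
Lemmas~\ref{lem:ver}(b),(c) and~\ref{lem:chain} give a $(2,\gamma_0,\gamma_n,\zeta)$-gadget from $1$ to $j$, of size $2^{O(k/\log k)}\le2^k$ and with defect at most $n\zeta^2\le\zeta$. Let $H$ be the graph of its outer edges. It is $K_{k+1}$-free, and its ports induce $K_{j+1}$-free graphs. In any coloring of $H$ without a monochromatic $K_k$, alternative (G2) holds for $R\equiv1$. So the ports carry weights $R_P$ of average mass at least $1-\zeta$ that are $(\{\text{red},\text{blue}\},j,\gamma_n)$-rich.

Let $W=W(n',1/4)$, where $n'=a+(k-aj)<2a$. Call the first $a$ labels \emph{large} and the others \emph{small}. Form the lift of $W$ with a prime between $4^k$ and $2\cdot4^k$, and assign distinct directions to the pairs $(P,x)$, where $P$ is a port and $x\in P$. Replace each vertex of the lift by a copy of $H$; these are the parts.

Consider an edge of a copy of $W$ in the direction of $(P,x)$. Each of its ends has a label on the line containing the edge. It \emph{contributes} the set $P$ in its part if this label is large, and $\{x\}$ otherwise. We join the two contributions completely. A clique meeting several parts lies over one line of one copy of $W$, so it has at most $aj+(k-aj)=k$ vertices. The neighbors of a vertex in another part lie in a port, and $j\le k/2$. The graph has $2^{O(k)}$ vertices. A random edge is obtained by choosing uniformly a pair $(P,x)$, a copy in its direction, an edge of this copy, and a vertex in each contribution.

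Fix a coloring of vertices and edges as in the definition of a tester, and weights $R_P$ in every part. Given $(P,x)$, call a part \emph{blue} if its vertex $x$ is blue and $R_P$ keeps mass at least $1/10$ when it is set to zero on the red vertices. Define \emph{red} parts symmetrically. For a random pair $(P,x)$, a given part is neither red nor blue with probability at most $2/10+\zeta\le1/4$. So, with probability at least $1/2$, at least half of the parts of the random copy of $W$ have a color, and at least a quarter have the same color, say blue. Then there are $n'$ blue parts on one line, one with each label.

On each large contribution take the probability measure proportional to $R_P$ on the blue vertices, and on each small contribution the point mass. Put $\xi=((n')^2\log^{10}k)^{-4}$, and suppose that blue edges have density at most $\xi$ between any two of these spaces. Apply Propositions~\ref{prop:count} and~\ref{prop:join} to the red graph, with $t'=\lceil k\log^5k\rceil$ draws and $J=k$. We may take
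\[
\log(1/\vartheta)=4n'+\frac{32t'}{\log^{10}k}+\frac{k(k+1)}{t'}=O\Bigl(\frac k{\log^5k}\Bigr).
\]
Thus $\vartheta/10\ge\gamma_n$, and in a large contribution every set of measure at least $\vartheta$ contains a red $K_j$. We obtain a red $K_k$, a contradiction.

So for some two contributions, at least a $\xi/100$-fraction of the edges between them are blue with blue ends. Hence we may take $\tau=\xi/(200\,e(W))=(\log k)^{-O(1)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:double}]
Let $\Gamma$ be the $(k,\tau)$-tester of Lemma~\ref{lem:tester}(b) if $k=2j$, and that of Lemma~\ref{lem:tester}(a) if $k=j+1$. Let $g$ be its order. Apply Proposition~\ref{prop:amp} to $G$ with $\eta=2^{-C_0j}$, with $\rho^2$ in place of $\rho$, and with the least permitted prime $q\ge g$. Every vertex set of density at least $\rho^2$ in the resulting graph $A$ contains a monochromatic $K_j$ under any coloring. Put $M=q^2N$. Number the parts of $\Gamma$ by distinct elements of $\FF_q=\{0,\dots,q-1\}$, and let $c(x)$ be the number of the part of $x$.

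\emph{The construction.} We first define a graph $G_1$ on $V(\Gamma)\times\Pi_q\times[M]$. The vertices with first coordinate $x$ form the \emph{layer} $L_x$. There are three types of edges.
\begin{enumerate}
\item[(i)] In $L_x$, put a copy of $A$ on $\ell\times[M]$ for every line $\ell$, so that the sets $\{f\}\times[M]$ are independent. If $k=j+1$, use only the lines of direction greater than $c(x)$.
\item[(ii)] For an edge $xy$ inside a part, join $(x,f,u)$ to $(y,f,u)$.
\item[(iii)] For an edge $xy$ between parts, join $(x,f,u)$ to $(y,f',u')$ if $f(c(y))=f'(c(x))$.
\end{enumerate}
Each layer has clique number at most $j$. A clique without edges of type (i) projects injectively to a clique of $\Gamma$. Suppose that a clique has an edge of type (i) in $L_x$, of direction $s$. Its vertices outside $L_x$ cannot be joined to both ends of this edge by type (ii). By (iii), they all lie over neighbors of $x$ in the part numbered $s$. If they include an edge of type (i), then by the same argument they lie in one layer and that edge has direction $c(x)$. Otherwise they project injectively to a clique in this neighborhood. So there are at most $j$ of them if $k=2j$. If $k=j+1$, then $s>c(x)$ rules out the first possibility, and there is at most one. Thus $G_1$ is $K_{k+1}$-free.

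If $k=2j$, let $G'$ consist of one copy of $G_1$ for each vertex of the triangle-free graph $W(2,1/g)$, with corresponding layers of adjacent copies completely joined. If $k=j+1$, obtain $G'$ from $G_1$ by joining each layer completely to a new independent layer of the same size. A clique containing a new edge lies in two layers, so $G'$ is $K_{k+1}$-free. It has $h=2^{O(k)}$ layers, where the constant does not depend on $C_0$. It has $N'=hq^5N$ vertices, and it is properly colored by the layer and the coefficient of $X^2$. For large $C$ we have $hq\le\chi'$, which gives both bounds.

\emph{Robustness.} Put $\delta=1/(4g)$, and let $C_0$ be so large that $2^{-C_0k}\le\delta/h$. Delete at most a $2^{-C_0k}$-fraction of the vertices, so that each layer loses at most a $\delta$-fraction. Suppose that the remaining graph has a coloring without a monochromatic $K_k$. Put $\vartheta=(\tau/8)^t(2N')^{-k/t}$ if $k=2j$, and $\vartheta=1/2$ if $k=j+1$. By \eqref{eq:rho}, we have $\rho\le\vartheta\delta$ and $\rho\le\vartheta\tau/8$.

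From each layer, repeatedly remove a set of undeleted vertices of density at least $\rho$ that contains no red $K_j$ or no blue $K_j$, for as long as possible. Color the removed vertices blue in the first case and red otherwise. Call the layer \emph{bad} if its undeleted uncolored vertices have density at least $\delta$. Every set of these vertices of density at least $\rho$ in the layer contains a $K_j$ in both colors.

If $k=j+1$, there is no bad layer, since an undeleted vertex of the attached layer would complete a monochromatic $K_k$. If $k=2j$, two completely joined layers cannot both be bad, by Proposition~\ref{prop:join} applied to the majority color between their uncolored sets. Since $W(2,1/g)$ is not $g$-colorable, some copy of $G_1$ has no bad layer. We work in such a copy, where at most a $2\delta$-fraction of each layer has no color.

Consider a copy of $A$ from (i). A set of blue vertices of density at least $\rho$ in it meets one of the at most $1/\rho$ removed sets in density at least $\rho^2$. It therefore contains a monochromatic $K_j$ that is not red. The same applies with the colors interchanged.

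Let $xy$ be an edge of $\Gamma$ with $c(x)<c(y)$. The edges between $L_x$ and $L_y$ split into complete bipartite graphs between sets $\ell\times[M]$ and $\ell'\times[M]$, where $\ell$ has direction $c(y)$ and $\ell'$ has direction $c(x)$. In each of them, less than a $\tau/8$-fraction of the edges are blue with blue ends. Indeed, for $k=j+1$ some vertex over $\ell'$ would otherwise extend a blue $K_j$ over $\ell$. For $k=2j$, the blue vertices would have density at least $\tau/8$ on both sides, with blue edge density at least $\tau/8$ between them, and Proposition~\ref{prop:join} would give a blue $K_k$. The same holds for red. So less than a $\tau/4$-fraction of the edges between $L_x$ and $L_y$ have the color of both ends.

Finally, choose $F$ as in \eqref{eq:sym} and independent uniform elements $u_c\in[M]$. The map
\[
x\longmapsto\bigl(x,\,F(c(x),\cdot),\,u_{c(x)}\bigr)
\]
embeds $\Gamma$ in $G_1$. It sends each vertex to a uniform vertex of its layer, and each edge between parts to a uniform edge between the two layers. Hence the image of a random edge of the tester has the color of both ends with probability less than $\tau/4$. On the other hand, all image vertices have a color with probability at least $1-2\delta g=1/2$. By the definition of a tester, the former probability is therefore at least $\tau/2$. This contradiction shows that $G'$ is $k$-robust.
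\end{proof}

\section{The remaining gaps}\label{sec:end}

The factor $\log\log k$ in Theorem~\ref{thm:2} is $\log(1/\tau)$ for the tester of Lemma~\ref{lem:tester}(b). If there are $(k,\tau)$-testers on $2^{O(k)}$ vertices for some fixed $\tau>0$, then the same proof gives $f(k)=2^{O(k)}$. Conversely, a $(k;2)$-Folkman graph with single vertices as parts is vacuously a $(k,1)$-tester. So the conjecture of Conlon, Fox, and Sudakov is equivalent to the existence of such testers, which we leave open.

Theorem~\ref{thm:r} improves on the bound of Balogh and Samotij when $r$ is at most a small multiple of $\sqrt{\log k/\log\log k}$, but not when $r$ is large compared with $k$. We do not know whether $\log f(k;r)\le k(r\log k)^{O(1)}$.

\end{document}
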